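\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{\mathbf{1}}
\DeclareMathOperator{\ord}{ord}
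\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\lpf}{lpf}

\title[Power savings for polynomial configurations]{Power savings for polynomial configurations over rings of integers and reflection positivity of Paley-type hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a polynomial Szemer\'edi theorem with a power saving. Let $K$ be a number field and let $P_1,\dots,P_k\in\mO_K[y_1,\dots,y_m]$ be algebraically independent forms of the same degree. We show that there is $c>0$ such that every subset of a large box $B\subseteq\mO_K$ with at least $|B|^{1-c}$ elements contains $k+1$ distinct points $x,x+P_1(y),\dots,x+P_k(y)$. The number of points is arbitrary. For example, every subset of $\{1,\dots,N\}$ of size $N^{1-c}$, with $N$ large, contains distinct $x,x+a,x+b$ such that $a^2+b^2$ is a square.

The theorem extends to inhomogeneous systems with nonsingular local zeros, and to every single intersective polynomial in any number of variables. In particular, the Furstenberg--S\'ark\"ozy theorem holds with a power saving over the ring of integers of every number field, and over all of its finite quotients regardless of their least prime factor. The main construction is a reflection positive probability measure attached to an arbitrary dense Paley-type hypergraph over a prime field.
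\end{abstract}

\maketitle

\section{Introduction}

The Furstenberg--S\'ark\"ozy theorem says that a set of integers of positive density has two elements differing by a nonzero square. Ackelsberg and Bergelson \cite{ab} set out to identify the general phenomenon behind it. They work over rings of integers of global fields and their finite quotients, relate the theorem to quasirandomness of Paley-type graphs, and ask about configurations with more than two points. This paper concerns the quantitative side of that program.

The strongest form that such a theorem can take is a \emph{power saving}, in which density $N^{-c}$ already forces the configuration. For differences given by an intersective polynomial in one variable over $\Z$, a power saving was recently obtained by OpenAI \cite{oai}. Behrend's construction \cite{behrend} rules one out for three-term arithmetic progressions, and the known upper bounds in the polynomial Szemer\'edi theorem are generally much weaker than a power saving.

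We show that power savings nevertheless hold for a large class of configurations of every length, over every number field. The class is defined by algebraic independence. Modulo a prime, algebraic independence makes the configurations form a dense hypergraph, just as square differences form the Paley graph. We use a very weak quasirandomness property of this hypergraph to build a multilinear form that satisfies H\"older's inequality and almost always detects the configuration.

The paper is organized as follows. Section~\ref{sec:results} states the results over rings of integers and compares them with earlier work. Section~\ref{sec:nondeg} reduces them to one theorem about $\Z^d$. Section~\ref{sec:rp} contains the construction for Paley-type hypergraphs. Section~\ref{sec:local} attaches to a finite set certain functions on a profinite group. Sections~\ref{sec:weyl} and~\ref{sec:count} compare configurations in the set with configurations in that group. The proof is completed in Section~\ref{sec:proof}, and Section~\ref{sec:open} describes the cases that we cannot treat.

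\section{Polynomial configurations over rings of integers and their quotients}\label{sec:results}

Let $K$ be a number field of degree $d$. We identify $\mO_K$ with $\Z^d$ by an integral basis and write $[N]=\{1,\dots,N\}$. Given $P=(P_1,\dots,P_k)$, a set is \emph{$P$-free} if it does not contain $k+1$ distinct points of the form $x,x+P_1(y),\dots,x+P_k(y)$. A polynomial is \emph{intersective} if it has a root modulo every nonzero ideal.

\begin{theorem}\label{thm:main}
Let $P_1,\dots,P_k\in\mO_K[y_1,\dots,y_m]$ have the same degree $D\ge1$, and suppose that their leading forms are algebraically independent over $K$. Assume one of the following.
\begin{enumerate}[(a)]
\item The $P_j$ are homogeneous.
\item For every prime $\p$, the $P_j$ have a common zero in $\mO_\p^m$ at which their Jacobian matrix has rank $k$, and for all but finitely many $\p$ it also has rank $k$ modulo $\p$.
\item $k=1$ and $P_1$ is intersective.
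\end{enumerate}
Then there is $c=c(K,P)>0$ such that every $P$-free set $A\subseteq[N]^d$ satisfies $|A|\ll_{K,P}N^{d-c}$.
\end{theorem}

For $k=1$ the condition on leading forms is automatic. If $P$ has no root modulo $I$, then $I$ is $P$-free. We therefore get a complete answer for two-point configurations.

\begin{corollary}
For a nonconstant $P\in\mO_K[y_1,\dots,y_m]$, the following are equivalent:
\begin{enumerate}[(i)]
\item $P$ is intersective;
\item $P$-free subsets of $[N]^d$ have size $o(N^d)$;
\item $P$-free subsets of $[N]^d$ have size $O(N^{d-c})$ for some $c>0$.
\end{enumerate}
\end{corollary}

For a finite quotient $R=\mO_K/I$, the bound in \cite{ab} has the form $|R|\lpf(R)^{-c}$, where $\lpf(R)$ is the size of the smallest residue field of $R$. For fixed $K$ and $P$ we can replace $\lpf(R)$ by $|R|$.

\begin{corollary}
Under the hypotheses of Theorem~\ref{thm:main}, there is $c>0$ such that, for every nonzero ideal $I$, every $P$-free subset of $R=\mO_K/I$ has size $O_{K,P}(|R|^{1-c})$.
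\end{corollary}

\begin{proof}
Nonzero elements of $I$ have norm at least $|R|$ in absolute value. So $[N]^d$ injects into $R$ for some $N\gg_K|R|^{1/d}$. Apply Theorem~\ref{thm:main} in each translate of this cube and average.
\end{proof}

\begin{example}
Take $K=\Q$ and $P=(y_1^2-y_2^2,\,2y_1y_2)$. A subset of $[N]$ without distinct elements $x,x+a,x+b$ for which $a^2+b^2$ is a square has size $O(N^{1-c})$. In contrast, for any fixed ratio $a:b$, Behrend's construction gives a set of size $N^{1-o(1)}$ with no such triple in that ratio.
\end{example}

For $k\ge2$, a common root cannot replace hypotheses (a) and (b).

\begin{example}
The polynomials $P_1=y_1^2+y_2^2+3y_1^4$ and $P_2=2P_1+3y_2^4$ vanish at $0$ and have algebraically independent leading forms. If $3^e$ exactly divides $\gcd(y_1,y_2)$, then $3^{2e}$ exactly divides $P_1(y)$, and $3^{4e}$ divides $P_2(y)-2P_1(y)$. Given $\eps>0$, use \cite{behrend} to choose $b$ and a set $B\subseteq\Z/3^b\Z$ of size at least $3^{(1-\eps)b}$ without nontrivial three-term progressions. Let $A$ consist of the positive integers whose last digit in base $3^b$ is $0$ and whose other digits lie in $B$, all written with a fixed number of digits. A configuration in $A$ has $i=\lfloor 2e/b\rfloor\ge1$, so $4e\ge(i+1)b$, and its $i$th digits form a nontrivial progression in $B$. Thus $A$ is $P$-free, and there is no power saving.
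\end{example}

We now discuss earlier work. The qualitative form of Theorem~\ref{thm:main} is contained in the theorems of Bergelson--Leibman \cite{bl}, Bergelson--Leibman--Lesigne \cite{bll} and Bergelson--Robertson \cite{br}. The case $K=\Q$, $k=m=1$ is due to OpenAI \cite{oai}, following quasipolynomial bounds of Green and Sawhney \cite{gs} for squares. The exponent in \cite{oai} depends only on the degree, whereas ours may depend on $P$. For one polynomial in several variables, Doyle and Rice \cite{dr} obtained quasipolynomial savings under smoothness assumptions. Over $\F_q[t]$, Green \cite{green} obtained power savings for two-point configurations by the polynomial method. For longer polynomial progressions in $\Z$, the bounds of Prendiville \cite{prendiville}, Peluse--Prendiville \cite{pp} and Peluse \cite{peluse} are of logarithmic or iterated logarithmic type. We know of no earlier power saving for a general class of configurations with three or more points, apart from those obtained by iterating the two-point case.

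Several ideas in the proof are borrowed. The plan of using a reflection positive law on tuples at each prime, allowing rare exceptional primes, and passing to progressions at those primes is, as we understand it, the plan of OpenAI's work on square and polynomial differences. We claim no novelty for this plan, although we use no result of \cite{oai}. The passage from reflection positivity to H\"older's inequality is the chessboard estimate \cite{fils}; see also \cite{cl}. Rescaling at a $p$-adic root is Lucier's device \cite{lucier}. Lemma~\ref{lem:moments} is a relative of the energy estimate of Bloom and Maynard \cite{bm}, and Section~\ref{sec:weyl} follows the degree lowering method of \cite{pp,peluse}. The main new ingredient is Proposition~\ref{prop:rp}, which treats hypergraphs of every uniformity by arranging that a reflection never separates more than one vertex from the rest of an edge.

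\section{Nondegenerate systems}\label{sec:nondeg}

Let $P_1,\dots,P_k:\Z^m\to\Z^d$ be polynomial maps with integer coefficients and degree at most $D$. Put $P_0=0$, and let $P^*=(P_1^*,\dots,P_k^*)$ be the homogeneous part of $P$ of degree $D$.

\begin{definition}
The system $P$ is \emph{nondegenerate} if the following hold for some $\Delta\in\N$.
\begin{enumerate}
\item[(N1)] The differential of $P^*:\R^m\to\R^{kd}$ is surjective at some point.
\item[(N2)] For every prime $p$ there are $\xi_p\in\Z_p^m$ and lattices $\Gamma_{p,a}\subseteq\Z_p^d$, $a\ge0$, with
\[
\Gamma_{p,0}=\Z_p^d,\qquad p^D\Gamma_{p,a}\subseteq\Gamma_{p,a+1}\subseteq p\Gamma_{p,a},
\]
such that the coefficients of $P^{p,a}(y)=P(\xi_p+p^ay)$ lie in $\Gamma_{p,a}^k$, and the image of the differential of $P^{p,a}$ at some point of $\Z_p^m$ contains $\Delta\Gamma_{p,a}^k$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:general}
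If $P$ is nondegenerate, then there is $c>0$ such that every $P$-free set $A\subseteq[N]^d$ has size $O(N^{d-c})$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main} assuming Theorem~\ref{thm:general}]
Regard each $P_j$ as a map $\Z^{md}\to\Z^d$. By the Jacobian criterion, the leading forms have Jacobian rank $k$ at some point of $\mO_K^m$. This gives (N1). For (N2), put $\mO_p=\mO_K\otimes\Z_p=\prod_{\p\mid p}\mO_\p$. In case (a), take $\xi_p=0$ and $\Gamma_{p,a}=p^{Da}\mO_p$, and differentiate at the point just chosen. In case (b), let $\xi_p$ be the given zero, take $\Gamma_{p,a}=p^a\mO_p$, and differentiate at $0$.

In case (c), compactness provides a root $\xi_p\in\mO_p^m$. Let $\mathfrak c_a\subseteq\mO_p$ be the ideal generated by the coefficients of $P^{p,a}$, and put $\Gamma_{p,a}=\mathfrak c_a\mathfrak c_0^{-1}$. The required inclusions hold because $P^{p,a}(0)=0$. At each $\p\mid p$, some partial derivative of $P^{p,a}$ has a coefficient dividing $D!\,\mathfrak c_a$. By Lagrange interpolation, it has a value on $\{0,\dots,D\}^m$ dividing $D!^{m+1}\mathfrak c_a$. The ideal $\mathfrak c_0$ is generated by the coefficients of $P$, so one $\Delta$ works for all $p$ and $a$.
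\end{proof}

From now on $P$ is a fixed nondegenerate system. Implied constants, and the constant $C$, may depend on $P$, and $C$ may change from line to line. The symbol $\E$ denotes an average.

\section{Reflection positivity of Paley-type hypergraphs}\label{sec:rp}

Let $X$ be a compact abelian group and $U$ a finite set. A subset of $X^U$, or a measure on it, is \emph{invariant} if it is preserved by adding the same element to every coordinate. We write
\[
\mu\bigl((G_u)_{u\in U}\bigr)=\int\prod_{u\in U}G_u(x_u)\,d\mu(x).
\]
The \emph{bias} of $\mu$ at a coordinate $u$ and a character $\chi$ is the total variation of the image of $\chi(x_u)\mu$ under the map that forgets $x_u$. For a probability measure it equals
\[
\int\bigl|\E_\mu[\chi(x_u)\mid x_{u'},\ u'\ne u]\bigr|\,d\mu.
\]
Bias is subadditive in $\mu$, is multiplicative under products, and does not increase when other coordinates are forgotten.

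In this section $p$ is a large prime and $\Omega=\F_p^d$. We identify sets with their indicator functions. A set has \emph{bounded complexity} if it is defined by a first-order formula of bounded length in the language of rings, with arbitrary parameters from $\F_p$. We use Kowalski's form of the Weil bound \cite{kowalski}: the sum of a nontrivial additive character over a subset of $\F_p$ of bounded complexity is $O(\sqrt p)$.

\begin{lemma}\label{lem:weil}
Let $T\subseteq\Omega^n\times\Omega$ be invariant and of bounded complexity, and put $\bar T(u)=\E_xT(u,x)$. Then $|\E_xT(u,x)\chi(x)|\ll p^{-1/2}$ for all $u$ and all $\chi\ne1$. The operator $L^2(\Omega)\to L^2(\Omega^n)$ with kernel $T(u,x)-\bar T(u)$ has norm $O(p^{-1/2})$.
\end{lemma}

\begin{proof}
For the first claim, sum along a coordinate on which $\chi$ is nontrivial. The operator kills constants and commutes with translations. So it sends distinct characters to orthogonal functions, and the second claim follows from the first.
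\end{proof}

Consider the hexagon $\mathsf H=\Z/6\Z$. Each reflection $c\mapsto t-c$, with $t$ odd, exchanges two arcs of three consecutive vertices. Put $g(c)=c+2$ for even $c$ and $g(c)=c-2$ for odd $c$. The map $g$ commutes with these reflections, and neither $g$ nor $g^2$ has a fixed point. Let
\[
I_j=\{j\}\times[14],\qquad I=I_1\cup\dots\cup I_k,\qquad V=\mathsf H^I,\qquad s=|V|.
\]
Let $v_0=0\in V$, and obtain $v_j$ from $v_0$ by applying $g$ in all coordinates of $I_j$. A \emph{mirror} $\rho$ is one of the three reflections, acting in a single coordinate of $V$. It exchanges two halves $V^+$ and $V^-$, given by the two arcs. A measure $\lambda$ on $X^V$ is \emph{reflection positive} if it is preserved by every mirror $\rho$ and
\begin{equation}\label{eq:rp}
\int\Phi(x|_{V^+})\,\Phi((x\circ\rho)|_{V^+})\,d\lambda(x)\ge0
\end{equation}
for every bounded real $\Phi$. Products of reflection positive measures are reflection positive.

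\begin{lemma}\label{lem:chess}
Let $\lambda$ be reflection positive, and put $\Lambda(G)=\lambda(G,\dots,G)$. For bounded real functions $G_v$,
\[
|\lambda((G_v)_{v\in V})|\le\max_v\Lambda(G_v).
\]
In particular, the value of $\Lambda$ at an average of functions is at most its largest value at one of them.
\end{lemma}

\begin{proof}
Among all assignments of the given functions to $V$, with repetitions allowed, choose one maximizing $|\lambda|$. By \eqref{eq:rp} and Cauchy--Schwarz, it remains a maximizer if we keep either half of a mirror and replace the other half by its reflection. In one coordinate, keeping the arcs $\{0,1,2\}$, $\{5,0,1\}$, $\{3,4,5\}$ in turn changes the six slices to $abccba$, then $abbaaa$, then $aaaaaa$. Doing this in every coordinate gives a constant maximizer, whose value is nonnegative by \eqref{eq:rp}. The last assertion follows by multilinearity.
\end{proof}

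\begin{proposition}\label{prop:rp}
Let $S\subseteq\Omega^{k+1}$ be invariant, of bounded complexity, and of density $\gg1$. For large $p$ there are invariant probability measures $\lambda,\kappa,\kappa'$ on $\Omega^V$ such that:
\begin{enumerate}[(1)]
\item $\lambda$ is reflection positive;
\item $\lambda=(1-\eps)\kappa+\eps\kappa'$ with $0\le\eps\le p^{-2}$;
\item $(x_{v_0},\dots,x_{v_k})\in S$ for $\kappa$-almost every $x$;
\item $\lambda$ and $\kappa$ have bias at most $p^{-1/4}$ at every coordinate and every nontrivial character.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: a random map of the hexagon.}
Let $\mathsf B=\{1,2,3\}$. Give a map $\sigma:\mathsf H\to\mathsf B$ probability proportional to $e^{2n_1+n_3}$, where $n_1$ and $n_3$ count the adjacent and the opposite pairs on which $\sigma$ is constant. This law is preserved by the symmetries of the hexagon. Put $\tau_c=\sigma(c)$ and $\tau'_c=\sigma(5-c)$ for $c=0,1,2$. The pairs that cross between the two arcs contribute the factor
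\[
\exp\Bigl(\sum_{c=0}^2\ind_{\tau_c=\tau'_c}\Bigr)\exp\bigl(\langle e_{\tau_0}+e_{\tau_2},\,e_{\tau'_0}+e_{\tau'_2}\rangle\bigr),
\]
where $e_1,e_2,e_3$ are orthonormal. As matrices in $(\tau,\tau')$, the first factor is positive definite, and the second is positive semidefinite with positive diagonal. So the joint law of $(\tau,\tau')$ is a positive definite matrix. Let $c_0>0$ be its least eigenvalue.

\emph{Step 2: a family of hypergraphs.}
For $R\subseteq I$ put $U_R=\mathsf H^{I\setminus R}\times\mathsf B^R$. For $w,w'\in U_R$, write $w\to_jw'$ if $w'_i=g(w_i)$ for at least eight $i\in I_j\setminus R$. The relations $w\to_jw'$ and $w'\to_jw$ cannot both hold, since $g^2$ has no fixed point. An \emph{edge} of $U_R$ is a tuple $(w^0,\dots,w^k)$ such that, for each $j\ge1$, the vertex $w^j$ agrees with $w^0$ outside $I_j$ and $w^0\to_jw^j$. We say that $w^j$ has \emph{role} $j$. Two facts will be used.
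\begin{enumerate}
\item[(E1)] For distinct vertices $w,w'$ of an edge and $j\ge1$, the vertex $w'$ has role $j$ if and only if $w\to_jw'$. So two vertices have the same roles in all edges containing both.
\item[(E2)] If a mirror in a coordinate $i\in I_j\setminus R$ splits an edge, then it separates the vertex of role $j$ from all the others.
\end{enumerate}
Let $h_R(z)$, for $z\in\Omega^{U_R}$, be the product of $S(z_{w^0},\dots,z_{w^k})$ over all edges. Choose independent maps $\sigma_i$, $i\in R$, as in Step~1. Let $\sigma:V\to U_R$ act by $\sigma_i$ in coordinate $i\in R$ and by the identity elsewhere. Define an invariant measure $\lambda_R$ on $\Omega^V$, of mass at most $1$, by
\[
\int\Psi\,d\lambda_R=\E_\sigma\E_z\,h_R(z)\Psi(z\circ\sigma).
\]
It is preserved by all mirrors. If $|R|\le6$, then $(\sigma(v_0),\dots,\sigma(v_k))$ is an edge, so $(x_{v_j})_j\in S$ on the support of $\lambda_R$.

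\emph{Step 3: $\lambda_\emptyset$ has mass $\gg1$.}
Fix a vertex $v$. Let $T_j(u_j,z_v)$ be the product of $S$ over the edges in which $v$ has role $j$, where $u_j$ lists the other variables that occur. By (E1), the lists $u_0,\dots,u_k$ are disjoint. Applying Lemma~\ref{lem:weil} to one list at a time gives
\[
\E_{u_0,\dots,u_k}\Bigl|\E_{z_v}\prod_jT_j(u_j,z_v)-\prod_j\bar T_j(u_j)\Bigr|\ll p^{-1/2}.
\]
So splitting $v$ into $k+1$ vertices, one for each role, changes $\E h_\emptyset$ by $O(p^{-1/2})$. Disjointness of the lists at other vertices is preserved, so we may split every vertex. The resulting hypergraph is contained in the complete $(k+1)$-partite one with parts of size $s$. By H\"older's inequality, its density in $S$ is at least $(\E S)^{s^{k+1}}\gg1$.

\emph{Step 4: positivity.}
Fix a mirror $\rho$ in a coordinate $i\in I_j$ and a function $\Phi$. Let $\mathcal Q_R$ be the integral \eqref{eq:rp} for $\lambda_R$. We claim that for large $p$,
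\begin{equation}\label{eq:pair}
\mathcal Q_R+p^{-1/3}\mathcal Q_{R\cup\{i\}}\ge0\qquad(i\notin R).
\end{equation}
We prove this with the maps $\sigma_{i'}$, $i'\in R$, fixed. Then $\Phi$ becomes a function of $z\in\Omega^{U^+}$, where $U^+$ is the positive half of $U_R$. Let $h^+(z)$ be the product of $S$ over the edges inside $U^+$. For $v\in U^+$, let $T_v(z,x)$ be the product over the edges that have $\rho v$ in role $j$ and all other vertices in $U^+$, where $x$ is the value at $\rho v$. By (E2),
\[
\mathcal Q_R=\E_{z,z'}(h^+\Phi)(z)\,(h^+\Phi)(z')\prod_{v\in U^+}T_v(z,z'_v)\prod_{w\in U^+}T_w(z',z_w).
\]
The kernel $T_v$ involves $z_w$ only for $w$ in $N(v)=\{w\in U^+:w\to_j\rho v\}$. We cannot have both $w\in N(v)$ and $v\in N(w)$, because the latter gives $\rho v\to_jw$. Now fix all variables except $z'_v$ and $z|_{N(v)}$. It follows that no factor other than $T_v(z,z_v')$ depends on both of these. By Lemma~\ref{lem:weil} and Cauchy--Schwarz, replacing $T_v(z,z'_v)$ by $\bar T_v(z)$ costs $O(p^{-1/2}\E h^+\Phi^2)$. Replace all the kernels in turn. What remains is a square, so
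\[
\mathcal Q_R\ge-O(p^{-1/2})\,\E h^+\Phi^2.
\]
In $\mathcal Q_{R\cup\{i\}}$, fix $z\in\Omega^{U_{R\cup\{i\}}}$ and average over $\sigma_i$ first. By Step~1, this average is at least $c_0$ times the value of $\Phi^2$ for any one restriction $\tau$ of $\sigma_i$ to the positive arc. Take $\tau$ to be a bijection onto $\mathsf B$. It identifies $U^+$ with $U_{R\cup\{i\}}$, and every edge of the latter is an edge of the former. Hence $h_{R\cup\{i\}}\ge h^+$ and $\mathcal Q_{R\cup\{i\}}\ge c_0\E h^+\Phi^2$. This proves \eqref{eq:pair}.

Let $\lambda$ be the normalization of $\sum_Rp^{-|R|/3}\lambda_R$. Let $\kappa$ and $\kappa'$ be the normalizations of the parts with $|R|\le6$ and $|R|\ge7$. Pairing $R$ with $R\cup\{i\}$ gives (1). Step~3 gives $\eps\ll p^{-7/3}$, hence (2), and Step~2 gives (3). The measure $\lambda_\emptyset$ has bias $O(p^{-1/2})$ by Lemma~\ref{lem:weil}, and the other terms have total mass $O(p^{-1/3})$. This gives (4).
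\end{proof}

\section{Local measures and profinite lifts}\label{sec:local}

\subsection{Measures at one prime}

We use the following form of Hensel's lemma.

\begin{lemma}\label{lem:hensel}
Let $\Phi:\Z_p^m\to\Z_p^n$ be a polynomial map over $\Z_p$. Suppose that the image $E$ of its differential at $y_0$ contains $p^e\Z_p^n$. Then $\Phi$ sends the uniform measure on $y_0+p^{e+1}\Z_p^m$ to the uniform measure on $\Phi(y_0)+p^{e+1}E$.
\end{lemma}

\begin{proof}
In a basis of $E$, the map $u\mapsto p^{-e-1}(\Phi(y_0+p^{e+1}u)-\Phi(y_0))$ has integral coefficients and is congruent modulo $p$ to a surjective linear map. By Hensel lifting, its fibers modulo each power of $p$ have equal size.
\end{proof}

An invariant probability measure on $\Gamma_{p,a}^U$ is \emph{mixing} if its bias at every coordinate and every character $\chi$ is at most $(\ord\chi)^{-\theta}$, where $\theta$ is fixed in the next lemma. It has \emph{level one} if, given their residues modulo $p\Gamma_{p,a}$, the coordinates are independent and uniform in their cosets.

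Let $\nu_{p,a}$ be the law of $(x+P_j^{p,a}(y))_{j=0}^k$ for uniform $x\in\Gamma_{p,a}$ and $y\in\Z_p^m$. Let $S_{p,a}$ be the set of reductions modulo $p\Gamma_{p,a}$ of these tuples, where $y$ ranges over the points at which the differential maps onto $\Gamma_{p,a}^k$.

\begin{lemma}\label{lem:natural}
There is $\theta\in(0,1/4]$ such that, for all large $p$ and all $a$, the measure $\nu_{p,a}$ is mixing and $S_{p,a}$ satisfies the hypotheses of Proposition~\ref{prop:rp}, uniformly in $p$ and $a$.
\end{lemma}

\begin{proof}
Choose a basis of $\Gamma_{p,a}$. For $p\nmid\Delta$, some maximal minor $J(y)$ of the Jacobian matrix is nonzero modulo $p$. Its degree is at most $D'=kdD$, and
\begin{equation}\label{eq:sublevel}
\operatorname{meas}\{y\in\Z_p^m:p^e\mid J(y)\}\le mD'p^{-e/(mD')}.
\end{equation}
This standard estimate follows by factoring over $\overline{\Q}_p$ when $m=1$, and by induction on $m$ in general.

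By Lemma~\ref{lem:hensel}, the part of $\nu_{p,a}$ with $p\nmid J(y)$ is uniform on cosets modulo $p$. Fix modulo $p$ the variables not used as columns of the minor. The resulting density on $\Omega^{k+1}$ counts nonsingular solutions of $kd$ equations in $kd$ unknowns, so it is at most $D^{kd}$ by B\'ezout's theorem. It follows that $S_{p,a}$, which is invariant and of bounded complexity, has density $\gg1$. It also follows that this density is a sum of boundedly many indicators of invariant sets of bounded complexity. By Lemma~\ref{lem:weil} and \eqref{eq:sublevel}, the bias at characters of order $p$ is $O(p^{-1/2}+p^{-1/(mD')})$.

Let $\chi$ have order $p^l$ with $l\ge2$, and put $e=\lfloor l/2\rfloor-1$. By Lemma~\ref{lem:hensel}, the part of $\nu_{p,a}$ with $p^{e+1}\nmid J(y)$ is preserved by translating any single coordinate by $p^{l-1}\Gamma_{p,a}$. So it has zero bias at $\chi$. The remaining part has mass $O(p^{-l/(3mD')})$.
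\end{proof}

Fix $p_0\ge\max(\Delta,256)$ beyond which Lemma~\ref{lem:natural} and Proposition~\ref{prop:rp} apply, and put
\[
W=\prod_{p\le p_0}p^{2v_p(\Delta)+1}.
\]
For $q\in\N$, let $\Gamma_q\subseteq\Z^d$ be the lattice whose completion at each $p$ is $\Gamma_{p,v_p(q)}$. Then $q^D\Z^d\subseteq\Gamma_q$ and $\Gamma_{qr}\subseteq r\Gamma_q$. When $q$ is understood, we take $a=v_p(q)$ and drop it from the notation.

For $p>p_0$, let $\lambda_p=(1-\eps_p)\kappa_p+\eps_p\kappa'_p$ be the measures of level one on $\Gamma_{p,a}^V$ obtained by applying Proposition~\ref{prop:rp} to $S_{p,a}$. The measure $\lambda_p$ is reflection positive. Let $\bar\kappa_p$ be the marginal of $\kappa_p$ at $v_0,\dots,v_k$. The measures $\lambda_p$, $\kappa_p$ and $\bar\kappa_p$ are mixing. Being invariant, all our measures are also defined on powers of any coset of $\Gamma_{p,a}$. For $W\mid r$ we write $\mu^{(r)}=\bigotimes_{p\nmid r}\mu_p$.

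Let $r=Wt$, with $t$ squarefree and coprime to $W$. Points $a_0,\dots,a_k$ in one coset of $\Gamma_q$ are \emph{attainable modulo $r$} if, for each $p\mid r$, there is a probability density $w_p$ on $\Z_p^m$, periodic modulo $p^{v_p(r)}$, which $P^{p,a}$ sends to the uniform measure on $(a_j-a_0)_{j=1}^k+(r\Gamma_{p,a})^k$. Lemma~\ref{lem:hensel} has three consequences.
\begin{enumerate}
\item[(A1)] Every coset of $\Gamma_q$ contains a tuple attainable modulo $W$. Indeed, take $e=v_p(\Delta)$, and restrict the ball in the lemma to the preimage of one coset of $p^{2e+1}\Gamma_{p,a}^k$.
\item[(A2)] The condition at $p\mid t$ holds if the tuple reduces to an element of $S_{p,a}$.
\item[(A3)] For $p>p_0$, the measure $\bar\kappa_p$ is the law of $(x+P_j^{p,a}(y))_j$ when $y$ has a suitable probability density $w_p$, periodic modulo $p$.
\end{enumerate}

\subsection{Lifts of a finite set}

Fix $A\subseteq[N]^d$ with $N$ large. A \emph{cell} is a set $\cC=(b+\Gamma)\cap B$, where $b\in\Z^d$, $\Gamma\le\Z^d$ has finite index, and $B$ is a half-open cube. The coset and the cube are part of the data. Let $\hat\Gamma$ be the profinite completion of $\Gamma$. Define real functions on $b+\hat\Gamma$ by
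\[
F_{\cC,n}(x)=\frac{[\Z^d:\Gamma]}{\vol B}\sum_{x'\in A\cap\cC}\ \sum_{\ord\chi=n}\chi(x-x'),\qquad
F_\cC^{Q,r}=\sum_{n\le Q,\ (n,r)=1}F_{\cC,n},
\]
where $\chi$ ranges over characters of $\hat\Gamma$. We regard the \emph{lift} $F_\cC^{Q,r}$ as a function of the coordinates $p\nmid r$ only. It need not be nonnegative. Orthogonality of characters gives two identities.
\begin{enumerate}
\item[(L1)] Divide $B$ into equal cubes, and divide $b+\Gamma$ into cosets of a sublattice whose index in $\Gamma$ involves only primes dividing $r$. Then $F_\cC^{Q,r}$ is the average of $F_{\cC'}^{Q,r}$ over the resulting cells $\cC'$.
\item[(L2)] If $\cC'=(b'+t\Gamma)\cap B$ with $b'\in b+\Gamma$, then $F_{\cC',n'}=\sum_{n/(n,t)=n'}F_{\cC,n}$ on $b'+t\hat\Gamma$.
\end{enumerate}
For squarefree $t$ coprime to $W$, the \emph{$t$-extension} of $F_\cC^{Q,W}$ is the sum of the $F_{\cC,n}$ with $(n,W)=1$ and $n/(n,t)\le Q$. By (L2), averaging it at the primes dividing $t$ over the coset $b'+t\hat\Gamma$ gives exactly $F_{\cC'}^{Q,Wt}$.

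Call a function \emph{tame} if its $L^u$ norm is $O_{u,\eps}(N^\eps)$ for every finite $u$ and every $\eps>0$, uniformly in the other data.

\begin{lemma}\label{lem:moments}
There is $\gamma_0=\gamma_0(d)>0$ with the following property. If $\cC$ has side at least $N^{1/2}$ and its lattice has index at most $N^{\gamma_0}$, then $\sum_{n\in\cD}F_{\cC,n}$ is tame for every $\cD\subseteq[1,N^{\gamma_0}]$.
\end{lemma}

\begin{proof}
All orders in this proof are at most $N^{\gamma_0}$. Let $H$ be the side and $\iota$ the index. A character of order $n$ satisfies
\begin{equation}\label{eq:equi}
\frac{\iota}{\vol B}\sum_{x\in\cC}\chi(x-b)=\ind_{\chi=1}+O(\iota^2n/H).
\end{equation}
For small $\gamma_0$, the Gram matrix of our characters on $\cC$ is therefore close to the identity, and $\sum_n\|F_{\cC,n}\|_2^2\le2$. The same holds for the cells with lattice $t\Gamma$, $t\le N^{\gamma_0}$. Write $F_n=F_{\cC,n}$. By (L2) and M\"obius inversion over $t\mid n'$,
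\begin{equation}\label{eq:bessel}
\sum_{(n'',n')=1}\|F_{n'n''}(x,\cdot)\|_2^2\le2\cdot4^{\omega(n')}=N^{o(1)}
\end{equation}
for every value $x$ of the coordinates at the primes dividing $n'$. Here $\omega$ counts prime factors.

Fix $n_1,\dots,n_{u-1}$. Factor each $n$ as $n'n''$, where $n'$ is composed of the primes dividing $n_1\cdots n_{u-1}$ and $n''$ is coprime to them. By Rankin's bound there are $N^{o(1)}$ possible $n'$. By \eqref{eq:bessel}, the conditional expectation of $\sum_nF_n^2$, given the coordinates at those primes, is at most $N^{o(1)}$. Induction on $u$ gives $\int(\sum_nF_n^2)^u\le N^{o(1)}$.

Bourgain's square function inequality \cite{bourgain} states that a function on a product probability space, with Efron--Stein components $G_T$ vanishing for $|T|>\omega_0$, satisfies $\|\sum G_T\|_{2u}\le C_u^{\omega_0}\|(\sum G_T^2)^{1/2}\|_{2u}$. In our case $\omega_0=o(\log N)$. Each $G_T$ is the sum of the $F_n$, $n\in\cD$, whose set of prime factors is $T$, and there are $N^{o(1)}$ such $n$. The lemma follows.
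\end{proof}

All cells and orders below will be in the range of this lemma.

\begin{lemma}\label{lem:tail}
Let $t$ be squarefree and $|U|\le s$. For $p\nmid r$, let $\mu_p$ be an invariant probability measure on $\Gamma_{p,a}^U$ which is mixing if $p\nmid t$ and has level one if $p\mid t$. Suppose that the $G_u$ are tame and that one of them involves only characters of order greater than $Q$. Then
\[
|\mu^{(r)}((G_u)_{u\in U})|\le(Q/t)^{-\theta/2}N^{o(1)}.
\]
\end{lemma}

\begin{proof}
Let $u_0$ be the coordinate in question. The conditional expectations of the $\chi(x_{u_0})$, given the other coordinates, transform by distinct characters under simultaneous translation. So they are orthogonal. The squared norm of each is at most its bias, which is at most $(Q/t)^{-\theta}$ when $\ord\chi>Q$. Now apply Cauchy--Schwarz and H\"older's inequality, using that each coordinate is uniformly distributed.
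\end{proof}

\section{A multilinear Weyl inequality}\label{sec:weyl}

Fix a constant $C_0$ and let $H=M^D$. A \emph{grid} is a set $\mathcal Y=y_0+n([L_1]\times\dots\times[L_m])$ contained in $[-C_0M,C_0M]^m$. We write $e(x)=e^{2\pi ix}$.

\begin{proposition}\label{prop:weyl}
Let $0<\delta\le1/2$ and $M\ge\delta^{-C}$. Let $f_0,\dots,f_k$ be $1$-bounded functions on $\Z^d$, supported in one cube of side $H$, and suppose that
\[
\Bigl|\sum_x\sum_{y\in\mathcal Y}\prod_{j=0}^kf_j(x+P_j(y))\Bigr|\ge\delta H^dM^m
\]
for some grid $\mathcal Y$. Then for each $j$ there is $\xi\in\R^d$, within $\delta^{-C}/H$ of a rational point of denominator at most $\delta^{-C}$, such that $|\sum_xf_j(x)e(\xi\cdot x)|\ge\delta^CH^d$.
\end{proposition}

For a function on a finite abelian group $G$, put $\partial_hf(x)=f(x+h)\overline{f(x)}$. The \emph{box norm} along multisets $E_1,\dots,E_n$ is given by
\[
\|f\|^{2^n}=\E_x\,\E_{h_i,h_i'\in E_i}\,\partial_{h_1-h_1'}\cdots\partial_{h_n-h_n'}f(x).
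\]
It is the Gowers norm $U^n$ when every $E_i$ is $G$. We use two theorems of Kravitz, Kuca and Leng \cite{kkl}, on box norm control and on concatenation. All functions are $1$-bounded.

\begin{enumerate}
\item[(K1)] Let $\beta_{ji}\in G$ and $Z\ge\delta^{-C}$. If $|\E_x\E_{z\in[Z]}\prod_{j=0}^kf_j(x+\sum_{i=0}^D\beta_{ji}z^i)|\ge\delta$, then each $f_t$ has box norm at least $\delta^C$ along the multisets $(\beta_{jD}-\beta_{tD})\cdot[-Z^D,Z^D]$, $j\ne t$, each repeated $O(1)$ times. The constants depend only on $k$ and $D$.
\item[(K2)] For every $n$ and every power of two $\ell$ there are $\ell'$ and $C$ as follows. Suppose that the box norm of $f$ along $E_{1,v},\dots,E_{n,v}$ is at least $\delta$ on average over $v$ in a finite set. Then, on average over $v_1,\dots,v_{\ell'}$, the box norm of $f$ along all the multisets $E_{j,v_{i_1}}+\dots+E_{j,v_{i_\ell}}$, with $j\le n$ and $i_1<\dots<i_\ell\le\ell'$, is at least $\delta^C$.
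\end{enumerate}

In \cite{kkl}, box norm control is stated for cubes in a lattice. To obtain (K1), apply it to the fixed polynomials $\sum_{i=1}^D\mathbf e_{ji}z^i$ in $\Z^{kD}$, pull back the functions by $\mathbf e_{ji}\mapsto\beta_{ji}-\beta_{0i}$, and average over translates in $G$. The cutoff to a cube is removed by smoothing it and expanding it in characters, since box norms of order at least two are invariant under modulation.

We also use Weyl's inequality in several variables; see \cite{gt}. If a real polynomial $\sum\alpha_\mathbf iy^\mathbf i$ of degree at most $D$ has exponential average of modulus at least $\delta$ on $\prod[L_i]$, and all $L_i\ge\delta^{-C}$, then some $n\le\delta^{-C}$ satisfies $\|n\alpha_\mathbf i\|_{\R/\Z}\le\delta^{-C}L^{-\mathbf i}$ for all $\mathbf i\ne0$.

\begin{proof}[Proof of Proposition~\ref{prop:weyl}]
The hypothesis forces $L_i\gg\delta M$, so the step $n$ of the grid is $O(1/\delta)$. Embed the cube in $G=(\Z/H'\Z)^d$, where $H'\asymp H$ is large enough to prevent wraparound. Put
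\[
T(f_0,\dots,f_k)=\E_{x\in G}\E_{y\in\mathcal Y}\prod_jf_j(x+P_j(y)).
\]
Say that a quantity is \emph{large} if its modulus is at least $\delta^{O(1)}$. A character of $G$ is \emph{major} if its frequency is within $\delta^{-O(1)}/H$ of a rational point of denominator at most $\delta^{-O(1)}$. There are $\delta^{-O(1)}$ major characters. By (N1), the $kd$ coordinates of $P^*$ are linearly independent.

\emph{Step 1: if $T(f_0,\dots,f_k)$ is large, then each $f_t$ has a large Gowers norm of bounded order.}
Let $Y=\lceil\delta^{-C'}\rceil$, with $C'$ to be chosen, and $Z=\lfloor\delta^{C}M/Y\rfloor$. For $v\in[Y]^m$ and $z\in[Z]$, replacing $y$ by $y+nzv$ changes $T$ negligibly. Average over $z$, fix a suitable $y$, and apply (K1). The box norm of $f_t$ along the multisets
\[
n^D(P_j^*-P_t^*)(v)\cdot[-Z^D,Z^D]
\]
is then large, with an exponent independent of $C'$. Apply (K2) with $\ell\ge d$. Outside a proportion $O(1/Y)$ of the tuples $(v_i)$, any $d$ of the vectors $(P_j^*-P_t^*)(v_i)$ are linearly independent, for each $j\ne t$. If $C'$ is large enough, some such tuple gives a large box norm. Each multiset in this norm consists of vectors of size $O(H)$ and gives every point of $G$ probability $O(Z^{-dD})\le\delta^{-O(1)}/|G|$. Hence $\E_h|\E_x\partial_{h_1}\cdots\partial_{h_u}f_t(x)|$ is large for some $u=O(1)$, and so is $\|f_t\|_{U^{u+1}}$.

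\emph{Step 2: characters.}
If $\chi_1,\dots,\chi_k$ are characters, then
\[
T(f_0,\chi_1,\dots,\chi_k)=\E_x(f_0\chi_1\cdots\chi_k)(x)\cdot\E_y\prod_j\chi_j(P_j(y)).
\]
Suppose this is large. Weyl's inequality for the coefficients of degree $D$, together with linear independence, shows that every $\chi_j$ is major.

\emph{Step 3: degree lowering.}
We prove the following by induction on $t$: if $T(f_0,\dots,f_t,\chi_{t+1},\dots,\chi_k)$ is large, then $T(f_0,\chi_1,\dots,\chi_k)$ is large for some characters $\chi_1,\dots,\chi_t$. The case $t=0$ is trivial. For $t\ge1$, write $f_j=\chi_j$ for $j>t$, and put
\[
\Psi=\E_y\Psi_y,\qquad\Psi_y(x)=\prod_{j\ne t}f_j(x+P_j(y)-P_t(y)).
\]
By Cauchy--Schwarz, $T$ remains large when $f_t$ is replaced by $\overline\Psi$. So $\Psi$ has a large Gowers norm. Suppose that $\|\Psi\|_{U^{u+2}}$ is large, where $u\ge1$. We show that $\|\Psi\|_{U^{u+1}}$ is large.

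There are a set $\mathcal H\subseteq G^u$ of large density and characters $\phi_h$ such that $\E_x\phi_h(x)\partial_{h_1}\cdots\partial_{h_u}\Psi(x)$ is large for $h\in\mathcal H$. Multiply by unimodular constants to make these numbers positive, and average over $h$. Expand the factor $\Psi(x+h_1+\dots+h_u)$ as an average over $y$. Every other factor of $\partial_{h_1}\cdots\partial_{h_u}\Psi(x)$ omits some $h_i$. So applying Cauchy--Schwarz once in each $h_i$ shows that
\[
\E_{h^0,h^1}\prod_{\omega\in\{0,1\}^u}\ind_{\mathcal H}(h^\omega)\,\Bigl|\E_{x,y}\prod_\omega\mathsf C^{|\omega|}\Bigl(\phi_{h^\omega}(x)\,\Psi_y\bigl(x+\textstyle\sum_ih_i^{\omega_i}\bigr)\Bigr)\Bigr|
\]
is large. Here $h^\omega=(h_i^{\omega_i})_i$ and $\mathsf C$ is complex conjugation. The inner average is a value of $T$, with unimodular constants in the places $j>t$ and the character $\prod_\omega\mathsf C^{|\omega|}\phi_{h^\omega}$ in place $t$. Whenever it is large, that character is major, by the induction hypothesis and Step~2. By the pigeonhole principle we may fix this character and then fix $h^1$. On a subset of $\mathcal H$ of large density we obtain $\phi_h=\prod_i\phi_h^{(i)}$, where $\phi_h^{(i)}$ does not depend on $h_i$. Therefore
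\[
\E_h\Bigl|\E_x\prod_i\phi_h^{(i)}(x)\,\partial_{h_1}\cdots\partial_{h_u}\Psi(x)\Bigr|^2
=\E_{x,x',h}\prod_i\phi_h^{(i)}(x')\,\partial_{h_1}\cdots\partial_{h_u}\partial_{x'}\Psi(x)
\]
is large. By Cauchy--Schwarz in each $h_i$, the right side is at most $\E_{x'}\|\partial_{x'}\Psi\|_{U^u}\le\|\Psi\|_{U^{u+1}}^2$, as required.

It follows that $\|\Psi\|_{U^2}$ is large. So $\Psi$ has a large Fourier coefficient, which means that $f_t$ can be replaced by a character. The induction hypothesis completes the step.

The case $t=k$ and Step~2 prove the proposition for $j=0$. For other $j$, subtract $P_j$ from all the polynomials; this preserves (N1).
\end{proof}

\section{Counting configurations}\label{sec:count}

By (N1), homogeneity and the submersion theorem, there is $w_\infty\in C_c^\infty(\R^m)$ such that the image of $w_\infty(y)\,dy$ under $P^*$ has density $1$ on a nonempty open set $\mathcal U\subseteq(-1/4,1/4)^{kd}$. Fix an integer $L\ge2$ and cubes $B_0^\circ,\dots,B_k^\circ$ from the division of $(0,1]^d$ into $L^d$ equal cubes, such that $(x_j-x_0)_{j=1}^k\in\mathcal U$ whenever $x_j\in B_j^\circ$ for all $j$. Cubes of the form $B_j=b+HB_j^\circ$, with a common $b\in\R^d$, are \emph{well placed at scale $H$}.

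\begin{proposition}\label{prop:count}
Let $\gamma_1>0$ be sufficiently small, and put $Q_1=N^{\gamma_1}$. Suppose that $A$ is $P$-free. Let $q,r\le Q_1$ and $N/Q_1\le H\le N$. Let $\cC_j=(a_j+r\Gamma_q)\cap B_j$, where $(a_j)$ is attainable modulo $r$ and the $B_j$ are well placed at scale $H$. Then
\[
\bigl|\bar\kappa^{(r)}(F_{\cC_0}^{Q_1,r},\dots,F_{\cC_k}^{Q_1,r})\bigr|\ll Q_1^{-\theta/3}.
\]
\end{proposition}

\begin{proof}
Put $M=H^{1/D}$ and $R=Q_1^{k+1}$. The exponents of $Q_1$ below do not depend on $\gamma_1$, which is chosen last.

\emph{Step 1: a weighted count.}
Take $w_p$ from the definition of attainability for $p\mid r$, and from (A3) for $p\nmid r$. Transfer it to $\xi_p+p^a\Z_p^m$ by the rescaling in (N2). Let $Y_q$ be the residue class modulo $q$ determined by the $\xi_p$. Fix a smooth $\varphi$ supported in $[-1,2]$ and equal to $1$ on $[0,1]$. Put $\varphi_t=\varphi(\log t/\log R)$ and
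\[
w=q^m\ind_{Y_q}\prod_{p\mid r}w_p\cdot\sum_t\varphi_t\prod_{p\mid t}(w_p-1),
\]
where $t$ ranges over squarefree integers coprime to $r$. This is a linear combination of indicators of residue classes with moduli at most $Q_1^C$, and the absolute values of its coefficients sum to at most $Q_1^C$. Define
\[
\cN(g_0,\dots,g_k)=\frac{[\Z^d:r\Gamma_q]}{H^dM^m}\sum_{x,y}w(y)w_\infty(y/M)\prod_jg_j(x+P_j(y)).
\]
Let $f_j=\ind_{A\cap\cC_j}$. Since $A$ is $P$-free, only the $O(M^{m-1})$ values of $y$ with some $P_i(y)=P_j(y)$, $i\ne j$, contribute to $\cN(f_0,\dots,f_k)$. So this count is $O(Q_1^{-1})$.

\emph{Step 2: replacing the sets by their lifts.}
Let $Q_2=\lceil Q_1^{C_2}\rceil$, with $C_2$ to be chosen. Divide $B_j$ into $Q_2^d$ equal cubes, and so divide $\cC_j$ into cells $\cC'$. Let $g_j$ equal $F_{\cC'}^{Q_2,1}$ on each $\cC'$ and vanish outside $\cC_j$. We claim that
\begin{equation}\label{eq:replace}
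\cN(g_0,\dots,g_k)=O(Q_1^{-1}).
\end{equation}
Fix a large even $u$. Expanding into characters and using \eqref{eq:equi} and Lemma~\ref{lem:moments}, we get $\sum_x|g_j(x)|^u\le N^{o(1)}H^d$, provided $\gamma_1$ is small in terms of $u$ and $C_2$. Put $g_j'=g_j\ind_{|g_j|\le Q_1}$. Then
\begin{equation}\label{eq:trunc}
\sum_x|g_j-g_j'|^{k+1}\le Q_1^{k+1-u}N^{o(1)}H^d.
\end{equation}
By H\"older's inequality in $x$, for large $u$ it suffices to prove \eqref{eq:replace} for the $g_j'$.

If that fails, then Step~1 and telescoping give
\[
|\cN(g_0',\dots,g_{j-1}',f_j-g_j',f_{j+1},\dots,f_k)|\ge Q_1^{-1}
\]
for some $j$. Expand $w$ into residue classes, and remove $w_\infty$ by partial summation. Proposition~\ref{prop:weyl} then gives a frequency $\xi$, within $Q_1^{C_1}/H$ of a rational point $\xi_0$ of denominator at most $Q_1^{C_1}$, such that
\begin{equation}\label{eq:coefficient}
\Bigl|\sum_x(f_j-g_j')(x)e(\xi\cdot x)\Bigr|\ge Q_1^{-C_1}H^d.
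\end{equation}
Here $C_1\ge1$ does not depend on $u$ or $C_2$. Take $C_2=3C_1$. By the definition of the lift and \eqref{eq:equi}, the sum of $(f_j-g_j)(x)e(\xi_0\cdot x)$ over each $\cC'$ is $O(Q_2^CH^{d-1})$. The function $e((\xi-\xi_0)\cdot x)$ varies by $O(Q_1^{-2C_1})$ on $\cC'$. Together with \eqref{eq:trunc}, for large $u$, these bounds contradict \eqref{eq:coefficient}. This proves \eqref{eq:replace}.

\emph{Step 3: evaluating the count.}
Expand the $g_j$ into cubes and characters, and $w$ into residue classes. There are $Q_2^{O(1)}$ terms, and the arithmetic factor in each has period $Q_2^{O(1)}$. In each residue class, replace the sum over $x$ by a volume, then $P$ by $P^*$, and then the sum over $y$ by an integral. The volume is a Lipschitz function of the shifts, so the total error is $Q_2^{O(1)}/M$.

By the choice of $w_\infty$, the real integral equals $(LQ_2)^{-d(k+1)}$ for every tuple of small cubes. At $p\mid r$, attainability makes the $k+1$ points independent and uniform in their cosets. At $p\nmid r$, the weights $1$ and $w_p$ give the measures $\nu_p$ and $\bar\kappa_p$. Put
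\[
c_t(Q)=\Bigl(\bigotimes_{p\mid t}(\bar\kappa_p-\nu_p)\otimes\nu^{(rt)}\Bigr)(F_{\cC_0}^{Q,r},\dots,F_{\cC_k}^{Q,r}).
\]
By (L1), the main term is $L^{-d(k+1)}\sum_t\varphi_tc_t(Q_2)$. Hence
\begin{equation}\label{eq:sieved}
\sum_t\varphi_tc_t(Q_2)=O(Q_1^{-1}).
\end{equation}

\emph{Step 4: lowering the level.}
The signed measure $\bar\kappa_p-\nu_p$ has total mass zero. So a tuple of characters contributes to $c_t(Q)$ only if each $p\mid t$ divides one of their orders, and $c_t(Q)=0$ for $t>Q^{k+1}$. Thus the quantity to be estimated is $\sum_tc_t(Q_1)=\sum_t\varphi_tc_t(Q_1)$.

Put $b_t=c_t(Q_2)-c_t(Q_1)$. For $z_p\in[0,1]$, the measures $z_p\bar\kappa_p+(1-z_p)\nu_p$ are mixing. Telescoping and Lemmas~\ref{lem:moments} and~\ref{lem:tail} give
\begin{equation}\label{eq:cube}
\Bigl|\sum_tb_t\prod_{p\mid t}z_p\Bigr|\le Q_1^{-\theta/2}N^{o(1)}.
\end{equation}
For real $\tau$, substitute
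\[
z_p=\zeta_1\frac{1+\cos(\tau\log p)}2+\zeta_2\frac{1+\sin(\tau\log p)}2+\zeta_3.
\]
The result is a polynomial in $\zeta$ of degree $\omega_0=o(\log N)$ which obeys \eqref{eq:cube} on $[0,1/3]^3$. By Lagrange interpolation, the same bound holds at $\zeta=(2,2i,-1-i)$ up to a factor $C^{\omega_0}=N^{o(1)}$. At that point $z_p=p^{i\tau}$. Thus $|\sum_tb_tt^{i\tau}|\le Q_1^{-\theta/2}N^{o(1)}$ uniformly in $\tau$. Fourier inversion for $\varphi$ gives the same bound for $\sum_t\varphi_tb_t$. Combining this with \eqref{eq:sieved} completes the proof.
\end{proof}

\section{Proof of the power saving}\label{sec:proof}

We now prove Theorem~\ref{thm:general}. Let $A\subseteq[N]^d$ be $P$-free, with $|A|=\alpha N^d$ and $N$ large. We must show that $\alpha\ll N^{-c}$. Take $Q_1$ from Proposition~\ref{prop:count}, and define $Q$, a fixed small power of $N$, by
\[
Q^{(d+1)s+1}=Q_1^{\theta/3}.
\]
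Fix $\eta\in(0,1/2]$ so small that
\begin{equation}\label{eq:eta}
(WL)^{ds}\bigl((WL)^\eta-1\bigr)\le\tfrac12.
\end{equation}

\emph{Step 1: an extremal cell.}
Let $\Lambda_q(G)=\lambda^{(W)}(G,\dots,G)$, formed with the measures belonging to $q$. Lemma~\ref{lem:chess} applies to $\Lambda_q$. By invariance, averaging a function over translates does not increase $\Lambda_q$.

A cell has \emph{type} $(q,l)$ if its lattice is $\Gamma_q$ and its side is $N/L^l$, where $l\ge0$ is an integer. Among all cells with $qL^l\le Q^2$, choose $\cC$ to maximize
\[
(qL^l)^{-\eta}\Lambda_q(F_\cC^{Q,W}).
\]
Only finitely many values occur. Let $(q,l)$ be the type of $\cC$, and put $H=N/L^l$ and $Y=\Lambda_q(F_\cC^{Q,W})$. The lift of the cell $[N]^d$ has mean $\alpha$, so
\[
\alpha^s\le(qL^l)^{-\eta}Y.
\]
Lemma~\ref{lem:moments} gives $Y\le N^{o(1)}$. If $qL^l>Q$, we are done. We therefore assume that $qL^l\le Q$ and show that $Y\ll Q^{-\theta/5}$.

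Let $r=Wt$, where $t\le Q^{1/2}$ is squarefree and coprime to $W$. Every cell $\cC'$ with lattice $r\Gamma_q$ and side $H/L$ satisfies
\begin{equation}\label{eq:extremal}
\Lambda_q(F_{\cC'}^{Q,r})\le(rL)^\eta Y.
\end{equation}
Indeed, $\Lambda_q$ and $\Lambda_{qr}$ agree on functions of the coordinates $p\nmid r$. By (L1), $F_{\cC'}^{Q,r}$ is an average of functions $F_{\cC''}^{Q,r}$, with $\cC''$ of type $(qr,l+1)$. Each of these is an average of translates of $F_{\cC''}^{Q,W}$. So \eqref{eq:extremal} follows from Lemma~\ref{lem:chess} and the choice of $\cC$.

\emph{Step 2: the small primes and the real place.}
Divide $\cC$ into $(WL)^d$ cells with lattice $W\Gamma_q$ and side $H/L$. By (L1), $Y$ is the average of $\lambda^{(W)}((F_{\cC_v}^{Q,W})_{v\in V})$ over the $(WL)^{ds}$ assignments of these cells to $V$. Each term is at most $(WL)^\eta Y$, by \eqref{eq:extremal} and Lemma~\ref{lem:chess}. By \eqref{eq:eta}, \emph{every} term is therefore at least $Y/2$.

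Using (A1), choose an assignment in which the cosets of $\cC_{v_0},\dots,\cC_{v_k}$ are attainable modulo $W$ and their cubes are well placed at scale $H$. With $\mathbf F=(F_{\cC_v}^{Q,W})_{v\in V}$, we have
\begin{equation}\label{eq:lower}
\lambda^{(W)}(\mathbf F)\ge Y/2.
\end{equation}

\emph{Step 3: the exceptional primes.}
Expanding the product of the measures $(1-\eps_p)\kappa_p=\lambda_p-\eps_p\kappa'_p$ gives
\begin{equation}\label{eq:expand}
\lambda^{(W)}(\mathbf F)\le|\kappa^{(W)}(\mathbf F)|+\sum_{t>1}t^{-2}|E_t|,\qquad
E_t=\Bigl(\bigotimes_{p\mid t}\kappa'_p\otimes\lambda^{(Wt)}\Bigr)(\mathbf F),
\end{equation}
where $t$ is squarefree and coprime to $W$. H\"older's inequality gives $|E_t|\le N^{o(1)}$. So the terms with $t>Q^{1/2}$ contribute at most $Q^{-1/2}N^{o(1)}$.

For $t\le Q^{1/2}$, replace every function in $E_t$ by its $t$-extension. By Lemma~\ref{lem:tail}, this costs $Q^{-\theta/4}N^{o(1)}$. Now condition on all residues modulo $t\Gamma_q$. Since the $\kappa'_p$ have level one, we obtain an average of values $\lambda^{(Wt)}((F_{\cC_v'}^{Q,Wt})_{v\in V})$, where the $\cC_v'$ have lattice $Wt\Gamma_q$ and side $H/L$. By Lemma~\ref{lem:chess} and \eqref{eq:extremal}, each has modulus at most $2t^{1/2}Y$. Since $\sum_{t>256}t^{-3/2}\le1/8$,
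\begin{equation}\label{eq:exceptional}
\sum_{t>1}t^{-2}|E_t|\le Y/4+O(Q^{-\theta/5}).
\end{equation}

\emph{Step 4: the term that detects the configuration.}
In $\kappa^{(W)}(\mathbf F)$, raise the level of the functions at $v_0,\dots,v_k$ from $Q$ to $Q_1$. By Lemma~\ref{lem:tail}, this costs $Q^{-\theta/2}N^{o(1)}$. Expand the remaining functions into characters. There are at most $Q^{(d+1)s}$ terms, each with a bounded coefficient.

Fix one term, and let $t\le Q^s$ be the product of the primes dividing the orders of its characters. Replace the functions at $v_0,\dots,v_k$ by their $t$-extensions. All the $\kappa_p$ are mixing, so this costs $Q_1^{-\theta/2}N^{o(1)}$. Condition on all residues modulo $t\Gamma_q$. Since the $\kappa_p$ have level one, the characters contribute a separate factor of modulus at most $1$. The remaining factor is
\[
\bar\kappa^{(Wt)}(F_{\cC'_0}^{Q_1,Wt},\dots,F_{\cC'_k}^{Q_1,Wt}),
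\]
where $\cC'_j\subseteq\cC_{v_j}$ has lattice $Wt\Gamma_q$ and the same cube as $\cC_{v_j}$. By Proposition~\ref{prop:rp}(3) and (A2), the cosets of these cells are attainable modulo $Wt$. As $Wt\le Q_1$, Proposition~\ref{prop:count} bounds this factor by $O(Q_1^{-\theta/3})$. Summing over the terms gives
\[
|\kappa^{(W)}(\mathbf F)|\ll Q^{-\theta/3}+Q^{(d+1)s}Q_1^{-\theta/3}\ll Q^{-\theta/3}.
\]

Inserting this and \eqref{eq:exceptional} into \eqref{eq:expand}, and using \eqref{eq:lower}, we get $Y/2\le Y/4+O(Q^{-\theta/5})$. Hence $\alpha^s\le Y\ll Q^{-\theta/5}$. This proves Theorem~\ref{thm:general}, and with it Theorem~\ref{thm:main}. \qed

\section{Open problems}\label{sec:open}

\subsection{Algebraically dependent polynomials}

Proposition~\ref{prop:rp} needs the local hypergraph to be dense. Our method therefore says nothing about $x,x+y,x+y^2$, or about differences $(y,y^2)$ in $\Z^2$.

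\begin{question}
Does a power saving hold for either of these configurations?
\end{question}

\subsection{Global function fields}

We have treated only number fields. In particular, we do not address the conjecture of \cite{ab} on jointly intersective polynomials over global function fields. An extension of our argument would need an analogue of (K1). In small characteristic it would also need a substitute for Lemma~\ref{lem:weil}, which fails over extension fields for images of additive polynomials.

\begin{question}
Does Theorem~\ref{thm:main} hold over global function fields whose characteristic is large in terms of $k$, $m$ and $D$?
\end{question}

\end{document}
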